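\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{prop}{section}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\del}{\partial}
\newcommand{\brs}[1]{\left| #1 \right|}
\newcommand{\IP}[1]{\left<#1\right>}
\newcommand{\til}[1]{\widetilde{#1}}
\newcommand{\N}{\nabla}
\newcommand{\FF}{\mathcal F}
\newcommand{\WW}{\mathcal W}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
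\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Pseudolocality for generalized Ricci flow]{Torsion, local entropy, and pseudolocality for generalized Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a pseudolocality theorem for generalized Ricci flow in every dimension. The initial hypothesis is a lower bound for the local entropy of one ball, which follows from weighted scalar curvature and isoperimetric bounds. The flow need not be complete or have bounded curvature. We ask only that the ball stay relatively compact and that the torsion obey a time-integrable bound near its boundary. The torsion condition is unnecessary on closed manifolds all of whose balls satisfy the entropy bound. It is void for Ricci flow, where the theorem removes the completeness hypothesis from pseudolocality.
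\end{abstract}


\maketitle

\section{Introduction}

Pseudolocality is the principle that Ricci flow cannot quickly create large curvature in a region which starts out almost Euclidean. Perelman \cite{Perelman} proved it on closed manifolds, assuming a scalar curvature lower bound and an almost Euclidean isoperimetric inequality on a ball. Chau, Tam and Yu \cite{CTY} treated complete flows of bounded curvature, Tian and Wang \cite{TW} gave a version with Ricci curvature and volume hypotheses, and Wang \cite{WangA, WangB} unified these results using local entropy. Streets \cite[Theorem 1.7]{Streets} allowed a weight in Perelman's hypotheses. The strongest results known to us are those of Huang and Peng \cite{HP1, HP2}, who assume no curvature bound, but require every time slice to be complete. In this paper we extend pseudolocality to \emph{generalized Ricci flow}. Our proof is local, so that even for Ricci flow it dispenses with completeness.

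Generalized Ricci flow is the system
\begin{align*}
\del_t g = - 2 \Rc + \tfrac{1}{2} H^2, \qquad \del_t H = - d d^*_g H
\end{align*}
for a metric $g$ and a closed three-form $H$, the \emph{torsion}, where $H^2_{ij} = H_{ikl} H_j^{\ kl}$. Background can be found in \cite{GRFbook}. Ricci flow is the case $H \equiv 0$. Throughout, manifolds are connected, without boundary, and of dimension $n \geq 2$, and flows are smooth on closed time intervals. Norms are full tensor norms, $B_t$ denotes an open $g_t$-ball, and $C$ is a constant depending only on $n$ unless stated otherwise. We set
\begin{align*}
\square = \del_t - \Delta, \qquad \KK = \brs{\Rm} + \brs{\N H} + \brs{H}^2.
\end{align*}

\subsection{Entropy monotonicity}

For $\tau > 0$ and a compactly supported $w \in W^{1,2}$ with $\int w^2 dV_g = 1$, let
\begin{align*}
\WW(g,H,w,\tau) = \int_M \left[ 4 \tau \brs{\N w}^2 + \tau \left(R - \tfrac{1}{12} \brs{H}^2\right) w^2 - w^2 \log w^2 \right] dV_g - \tfrac{n}{2} \log (4 \pi \tau) - n.
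\end{align*}
Following \cite{WangA}, for an open set $\Omega$ let $\mu(\Omega,g,H,\tau)$ be the infimum over those $w$ supported in $\Omega$; smooth $w$ give the same value. Put $\nu(\Omega,g,H,\tau) = \inf_{0 < s \leq \tau} \mu(\Omega,g,H,s)$. Along a flow we write $\mu_t(\Omega,\tau)$ and $\nu_t(\Omega,\tau)$.

The basic obstacle is that $\WW$ is not monotone, since its derivative contains the term $-\tfrac16 \brs{H}^2$ (see \cite[Chapter 6]{GRFbook}). Earlier work offsets this term with an auxiliary function, namely a torsion-bounding subsolution in \cite{GRFbook} and a solution of the conjugate dilaton flow in \cite{Streets} (see also \cite{Li}). These functions are controlled by the time integral of $\sup \brs{H}^2$. That integral diverges under the bound $\brs{H}^2 \leq \alpha/t$ which pseudolocality is meant to provide. We show that in this regime there is in fact no loss.

\begin{prop} \label{p:introclosed} (cf. Corollary \ref{c:closedmono}) There is $a = a(n) > 0$ such that every generalized Ricci flow on a closed manifold with $\brs{\Rm} + \brs{H}^2 \leq a/t$ for $t \in (0,T]$ satisfies
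\begin{align*}
\mu_T(M,\tau) \geq \mu_0(M,\tau + T), \qquad 0 < \tau \leq T.
\end{align*}
\end{prop}

The reason is that the Weitzenb\"ock formula extracts $\tfrac14 \brs{H}^2$ from the positive terms in the derivative of $\WW$, and $\tfrac14 > \tfrac16$. This fails near $t = 0$, where the curvature is too large. There we add a time-dependent multiple of the weighted $L^2$ norm of $H$ to $\WW$.

Our second ingredient is a way to localize the entropy which uses neither a differential Harnack inequality nor any information outside a compact set (Proposition \ref{p:local}). We give the conjugate heat flow a drift which keeps it away from the boundary. Since $\WW$ is diffeomorphism invariant, the drift costs only a Hessian term, and the Bochner formula controls exactly that term.

\subsection{Pseudolocality}

\begin{thm} \label{t:main} (cf. Theorem \ref{t:main2}) Given $n$ and $\alpha > 0$ there are $\delta, \Lambda > 0$ with the following property. Let $(M^n, g_t, H_t)$, $t \in [0,T]$, be a generalized Ricci flow, not necessarily complete. Fix $x_0 \in M$, $r > 0$ and a nonincreasing integrable function $k : (0,T] \to [0,\infty)$, and put
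\begin{align*}
\omega(t) = \Lambda \left( \sqrt{t} + \int_0^t k(s)\, ds \right).
\end{align*}
Assume that
\begin{enumerate}
\item $B_t(x_0,r)$ is relatively compact for each $t \in [0,T]$,
\item $\nu_0(B_0(x_0,r), 2T) \geq - \delta$,
\item $\brs{H} \leq k(t)$ on the shell $B_t(x_0,r) \setminus B_t(x_0, r - \omega(t))$ for each $t \in (0,T]$.
\end{enumerate}
Then for all $t \in (0,T]$ and $x \in B_t(x_0, r - \omega(t))$,
\begin{align*}
\left( \brs{\Rm} + \brs{\N H} + \brs{H}^2 \right)(x,t) \leq \frac{\alpha}{t}, \qquad \inj_{g_t}(x) \geq \frac{\sqrt{t}}{\alpha}.
\end{align*}
\end{thm}

\begin{rmk} Condition (3) is much weaker than a scale-invariant bound: it allows $k = K t^{-p}$ for any $K$ and any $p < 1$. The theorem says that irregularity can enter the ball only through its boundary, at a speed controlled by $t^{-1/2} + k(t)$. For constant $k$ it is effective for times of order $\min \{ r^2, r/k \}$. The closest earlier result is due to He and Yan \cite{HY}. They treat the $G_2$-Laplacian flow, and other perturbations of Ricci flow on closed manifolds, at a scale fixed by global bounds for $\brs{\del_t g + 2 \Rc}$ and $\inf R$. In our setting that time scale is at most of order $(\sup \brs{H})^{-2}$.
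\end{rmk}

\begin{rmk} Some condition like (1) is needed even for Ricci flow on surfaces, by an example of Topping (see \cite{Cheng}). The torsion term in (2) is needed too. Indeed on flat $\mathbb R^3$ with constant $H$ the metrics stay Euclidean, while $\brs{H}^2 = (\brs{H_0}^{-2} + t/2)^{-1}$.

We do not know whether (3) is needed. The ideal statement would omit it and have $\omega = \Lambda \sqrt{t}$, and we neither prove nor disprove this. The difficulty is that the flow has steady solitons, such as the five-brane of \cite{CHS}, which are almost Euclidean outside an arbitrarily thin throat supported by torsion. Without (3) one must rule out the rapid arrival of such a throat from outside the ball.
\end{rmk}

\subsection{Applications}

Recall from \cite{Streets} the generalized scalar curvature
\begin{align*}
R^{H,\phi} = R - \tfrac{1}{12} \brs{H}^2 + 2 \Delta \phi - \brs{\N \phi}^2.
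\end{align*}
Let $I_n^{\phi}$ be the best constant in $\Area(\del \Omega)^n \geq I_n^{\phi} \Vol(\Omega)^{n-1}$ for compact domains $\Omega$ in a given ball, both measures being weighted by $e^{-\phi}$, and let $c_n$ be the Euclidean constant. The first corollary extends \cite[Theorem 1.7]{Streets}, which is for complete flows with $H \equiv 0$. All four corollaries are proved in \S \ref{ss:applications}.

\begin{cor} \label{c:weighted} Given $n$ and $\alpha > 0$ there are $\delta, \epsilon > 0$ with the following property. Let $(M, g_t, H_t)$ be a generalized Ricci flow on $[0,T]$, $T \leq (\epsilon r)^2$, with each $B_t(x_0,r)$ relatively compact. Suppose that for some $\phi \in C^{\infty}(M)$ the initial data satisfy
\begin{align*}
R^{H,\phi} \geq - r^{-2}, \qquad \phi \geq - \delta, \qquad I_n^{\phi} \geq (1 - \delta) c_n \qquad \text{on } B_0(x_0,r).
\end{align*}
Suppose also that $\brs{H} \leq k(t)$ on $B_t(x_0,r) \setminus B_t(x_0,r/2)$, with $k$ nonincreasing and $\int_0^T k \leq \epsilon r$. Then $\KK \leq \alpha/t$ on $B_t(x_0,r/2)$ for $t \in (0,T]$.
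\end{cor}

When every ball is almost Euclidean, nothing need be assumed at positive times.

\begin{cor} \label{c:lifespan} Given $n$ and $\alpha > 0$ there are $\delta, \epsilon > 0$ with the following property. Suppose $M$ is closed and $\nu(B_0(x,r), g_0, H_0, r^2) \geq - \delta$ for all $x \in M$. Then the generalized Ricci flow starting from $(g_0,H_0)$ exists on $[0, (\epsilon r)^2]$, with $\KK \leq \alpha/t$ and $\inj_{g_t} \geq \sqrt{t}/\alpha$.
\end{cor}

For Ricci flow we may take $k = 0$, and the entropy bound is then needed only on balls whose size matches the scale.

\begin{cor} \label{c:ricci} Given $n$ and $\alpha > 0$ there is $\delta > 0$ with the following property. Let $(M,g_t)$ be a Ricci flow on $[0,T]$ with each $B_t(x_0, \delta^{-1} \sqrt{T})$ relatively compact, and suppose
\begin{align*}
\mu_0(B_0(x_0, \delta^{-1} \sqrt{\tau}), \tau) \geq - \delta, \qquad 0 < \tau \leq 2T.
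\end{align*}
Then $\brs{\Rm} \leq \alpha/t$ and $\inj_{g_t} \geq \sqrt{t}/\alpha$ on $B_t(x_0, \sqrt{t}/\alpha)$ for $t \in (0,T]$.
\end{cor}

Up to the factor $2$ in the range of scales, these are the curvature and injectivity radius estimates of \cite[Theorem 1.1]{HP2} with completeness removed. Estimates assuming only compactness of balls were known in dimensions two and three under initial curvature hypotheses \cite{Chen, ST}. In all dimensions Cheng \cite{Cheng} constructed some local solution obeying pseudolocality, whereas Corollary \ref{c:ricci} applies to every solution whose balls stay relatively compact. Finally we extend the strong uniqueness of Euclidean space, proved for Ricci flow in \cite{Chen} for $n \leq 3$ and in \cite{HP1} for all $n$.

\begin{cor} \label{c:unique} A generalized Ricci flow with complete time slices which starts from Euclidean $\mathbb R^n$ with $H_0 = 0$, and satisfies $\brs{H} \leq K(1 + d_t(0,\cdot))$ for some $K > 0$, is static.
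\end{cor}

\section{Entropy formulas} \label{s:entropy}

In this section we differentiate the entropy on a closed manifold, allowing errors in the flow equations and a drift in the conjugate heat equation. We then absorb the negative torsion term.

\subsection{Entropy with drift}

Let $N$ be closed, and let $g_t$ and $H_t$, $t \in [t_0,t_1]$, be metrics and closed three-forms with
\begin{align} \label{f:approx}
\del_t g = - 2 \Rc + \tfrac12 H^2 + E, \qquad \del_t H = d \left( - d^*_g H + F \right),
\end{align}
where $E$ is a symmetric two-tensor and $F$ is a two-form. Let $\tau = \tau_1 + t_1 - t$ with $\tau_1 > 0$. Suppose that $dm = (4 \pi \tau)^{-n/2} e^{-f} dV_g$ is a smooth family of probability measures with
\begin{align} \label{f:drift}
\del_t\, dm = L_{\N (f + 2 \varphi)}\, dm
\end{align}
for some smooth function $\varphi$. When $\varphi = 0$ this is the conjugate heat equation. Write $\WW(t)$ for the entropy of the function $w > 0$ defined by $dm = w^2 dV_g$, and set
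\begin{align*}
S &= \Rc - \tfrac14 H^2 + \N^2 f - \tfrac{1}{2\tau} g, & Q &= d^*_g H + i_{\N f} H,\\
G &= 2 \brs{\N^2 \varphi}^2 + \tfrac12 \brs{i_{\N \varphi} H}^2, & Z &= \brs{\Rm} + \brs{H}^2.
\end{align*}

\begin{lemma} \label{l:dW} In this setting
\begin{align*}
\frac{d \WW}{dt} \geq \int_N \left( \tau \brs{S}^2 + \tfrac{9}{20} \tau \brs{Q}^2 - \tfrac16 \brs{H}^2 \right) dm - C \tau \int_N \left( G + \brs{E}^2 + \brs{F}^2 \right) dm.
\end{align*}
\begin{proof} We have $\WW = \tau \FF + \int (f - n)\, dm$, where
\begin{align*}
\FF = \int_N \left( \brs{\N f}^2 + R - \tfrac{1}{12} \brs{H}^2 \right) dm = \int_N \left( \tr S + \tfrac16 \brs{H}^2 \right) dm + \frac{n}{2\tau}.
\end{align*}
Consider a variation $\dot g = h$, $\dot H = d \beta$, $\dot \tau = -1$ with $dm$ fixed, so that $\dot f = \tfrac12 \tr h + \tfrac{n}{2\tau}$. Perelman's formula \cite[\S 1]{Perelman} and the identity $\int \IP{d\beta, H} dm = 3 \int \IP{\beta, Q} dm$ give
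\begin{align*}
\dot \FF = - \int_N \left( \IP{h, S + \tfrac{1}{2\tau} g} + \tfrac12 \IP{\beta, Q} \right) dm
\end{align*}
(cf. \cite[Chapter 6]{GRFbook}). Therefore
\begin{align*}
\dot \WW = - \int_N \left( \tr S + \tfrac16 \brs{H}^2 + \tau \IP{h,S} + \tfrac{\tau}{2} \IP{\beta,Q} \right) dm.
\end{align*}
Pulling back by the flow of $- \N (f + 2 \varphi)$ leaves $\WW$ unchanged and makes $dm$ constant. It produces the variation
\begin{align*}
h = - 2 S - \tfrac{1}{\tau} g + E - 4 \N^2 \varphi, \qquad \beta = - Q + F - 2 i_{\N \varphi} H.
\end{align*}
Hence
\begin{align*}
\frac{d\WW}{dt} = \int_N \Big( 2 \tau \brs{S}^2 + \tfrac{\tau}{2} \brs{Q}^2 - \tfrac16 \brs{H}^2 - \tau \IP{E - 4 \N^2 \varphi, S} - \tfrac{\tau}{2} \IP{F - 2 i_{\N \varphi} H, Q} \Big) dm,
\end{align*}
and Young's inequality finishes the proof.
\end{proof}
\end{lemma}

\subsection{Absorbing the torsion}

\begin{lemma} \label{l:torsion} Let $J = \int_N \brs{H}^2 dm$. For $0 \leq \gamma \leq 1$,
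\begin{align} \label{f:weitz}
\int_N \left( \tau \brs{S}^2 + \tfrac{\gamma \tau}{2} \brs{Q}^2 \right) dm \geq \frac{\gamma}{4} J + \gamma \tau \int_N \left( \tfrac16 \brs{\N H}^2 - C Z \brs{H}^2 \right) dm.
\end{align}
Moreover
\begin{align} \label{f:dJ}
\frac{dJ}{dt} \geq - \int_N \left( 3 \brs{\N H}^2 + C \left( Z + \brs{E} + \brs{\N \varphi}^2 \right) \brs{H}^2 + 2 \brs{H} \brs{dF} \right) dm.
\end{align}
\begin{proof} Since $H$ is closed, $dQ = d d^*_g H + L_{\N f} H = - \Delta H + \Rm * H + L_{\N f} H$. Pairing with $H$ and integrating gives
\begin{align*}
3 \int_N \brs{Q}^2 dm = \int_N \left( \brs{\N H}^2 + 3 \IP{\N^2 f, H^2} + \Rm * H * H \right) dm.
\end{align*}
By the definition of $S$,
\begin{align*}
\IP{\N^2 f, H^2} \geq \tfrac{1}{2\tau} \brs{H}^2 - \brs{S} \brs{H}^2 - C Z \brs{H}^2.
\end{align*}
Multiplying by $\gamma \tau / 6$ and using $\brs{S} \brs{H}^2 \leq \brs{S}^2 + Z \brs{H}^2$ gives (\ref{f:weitz}).

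Next, (\ref{f:drift}) and integration by parts give $J' = \int ( \square \brs{H}^2 - 2 \langle \N \varphi, \N \brs{H}^2 \rangle )\, dm$. By (\ref{f:approx}),
\begin{align*}
\square \brs{H}^2 \geq - 2 \brs{\N H}^2 - C (Z + \brs{E}) \brs{H}^2 - 2 \brs{H} \brs{dF}.
\end{align*}
The drift term is at least $- \brs{\N H}^2 - 4 \brs{\N \varphi}^2 \brs{H}^2$, and (\ref{f:dJ}) follows.
\end{proof}
\end{lemma}

\begin{prop} \label{p:mono} There is $a = a(n) \in (0,1]$ with the following property. In the setting above, let $U \geq 0$ be continuous with $\brs{E}, \brs{F} \leq U$ and $\brs{H} \brs{dF} \leq U^2$, and put
\begin{align*}
\EE = \int_{t_0}^{t_1} \int_N \left[ \tau G + (1 + \tau U) \left( U + \brs{\N \varphi}^2 \right) \right] dm\, dt.
\end{align*}
\begin{enumerate}
\item If $\brs{H}^2 \leq k^2 + U$ for a constant $k$, then $\WW(t_1) \geq \WW(t_0) - \tfrac16 k^2 (t_1 - t_0) - C \EE$.
\item If $t_0 = 0$, $\tau_1 \leq t_1$ and $Z \leq a/t + U$, then $\WW(t_1) \geq \WW(0) - C \EE$.
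\end{enumerate}
\begin{proof} Item (1) is immediate from Lemma \ref{l:dW}. For item (2) define
\begin{align*}
\gamma(t) = \min \left\{ \frac{9t}{t_1}, \frac{9}{10} \right\}, \qquad
\lambda(t) = \begin{cases} t/5, & 0 \leq t \leq t_1/10,\\ (t_1/2 - t)/20, & t_1/10 \leq t \leq t_1/2,\\ 0, & t_1/2 \leq t \leq t_1. \end{cases}
\end{align*}
The function $\lambda$ is continuous and vanishes at both endpoints. Using $t_1 - t \leq \tau \leq 2 t_1$, one checks on each of the three intervals that
\begin{align} \label{f:weights}
0 \leq 3 \lambda \leq \frac{\gamma \tau}{6}, \qquad \gamma \tau \leq 18 t, \qquad \lambda' + \frac{\gamma}{4} - \frac16 \geq \frac{1}{120}.
\end{align}
As $\gamma/2 \leq 9/20$, Lemmas \ref{l:dW} and \ref{l:torsion} give
\begin{align*}
\frac{d}{dt} (\WW + \lambda J) \geq&\ \left( \frac{\gamma \tau}{6} - 3 \lambda \right) \int_N \brs{\N H}^2 dm + \left( \lambda' + \frac{\gamma}{4} - \frac16 \right) J\\
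&\ - C \int_N \left[ \gamma \tau \left( Z + U + \brs{\N \varphi}^2 \right) \brs{H}^2 + \tau G + \tau U^2 \right] dm.
\end{align*}
The hypothesis and (\ref{f:weights}) imply $\gamma \tau Z \leq 18 a + \gamma \tau U$ and $\gamma \tau \brs{H}^2 \leq 18 + \tau U$. Thus
\begin{align*}
\frac{d}{dt} (\WW + \lambda J) \geq \left( \frac{1}{120} - C a \right) J - C \int_N \left[ \tau G + (1 + \tau U) \left( U + \brs{\N \varphi}^2 \right) \right] dm.
\end{align*}
We choose $a$ so that the coefficient of $J$ is nonnegative, and integrate.
\end{proof}
\end{prop}

\begin{cor} \label{c:closedmono} (cf. Proposition \ref{p:introclosed}) A generalized Ricci flow on a closed manifold with $Z \leq a/t$ on $(0,T]$ satisfies $\mu_T(M,\tau) \geq \mu_0(M, \tau + T)$ for $0 < \tau \leq T$.
\begin{proof} On a closed manifold positive test functions suffice to compute $\mu$. Evolve the square of such a function backwards from time $T$ by the conjugate heat equation, and apply Proposition \ref{p:mono} (2) with $U = \varphi = 0$.
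\end{proof}
\end{cor}

\section{Localization} \label{s:local}

In this section we prove a version of Proposition \ref{p:mono} on shrinking domains. It plays the role of the almost monotonicity of local entropy in \cite{WangA, HP2}, which is derived there from a Harnack inequality on a complete flow. Forward heat solutions also serve as weights in those papers. Here they are used to produce the drift.

\subsection{Depth functions}

A \emph{lower barrier} for a function at $(x,t)$ is a smooth function on a backward parabolic neighborhood of $(x,t)$ which lies below it and agrees with it at $(x,t)$. Upper barriers are defined in the same way.

\begin{defn} A continuous function $\ell$ on $M \times [t_0,t_1]$ is a \emph{depth function of speed} $v > 0$ if
\begin{enumerate}
\item the set $\{\ell > 0\}$ is relatively compact in $M \times [t_0,t_1]$,
\item each $\ell(\cdot,t)$ is $1$-Lipschitz for $g_t$,
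\item at each point with $\ell > 0$ and $t > t_0$, there is a lower barrier $\til{\ell}$ with $\square \til{\ell} \leq - v$ at that point.
\end{enumerate}
\end{defn}

\noindent By (2), such a barrier has $|\N \til{\ell}| \leq 1$ at the point of contact.

Our depth functions are built from the distance to a point. Fix a smooth convex function $\xi$ on $[0,\infty)$ with $\xi = 2$ on $[0,1]$ and $\xi(s) = s$ for $s \geq 3$. Then $0 \leq \xi' \leq 1$ and $\xi - s \xi' \geq 0$. Given $x_0$ and $r$, set
\begin{align} \label{f:varrho}
d(x,t) = \min \{ d_t(x_0,x), r \}, \qquad \varrho = \sqrt{t}\, \xi \left( d/\sqrt{t} \right),
\end{align}
with $\varrho = d$ at $t = 0$. As a function of the two variables $d$ and $t$, $\varrho$ is nondecreasing in each and $1$-Lipschitz in $d$. Also $d \leq \varrho \leq d + 2 \sqrt{t}$. The next lemma is essentially \cite[Lemma 8.3]{Perelman}.

\begin{lemma} \label{l:distance} Let $(M,g_t,H_t)$ be a generalized Ricci flow on $[0,T]$ with each $B_t(x_0,r)$ relatively compact. Then $d$ is continuous and $\{d < r\}$ is relatively compact in $M \times [0,T]$. Moreover, suppose $t > 0$ and $d(x,t) < r$.
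\begin{enumerate}
\item If $\brs{\Rm} \leq 1/t$ on $B_t(x_0,\sqrt{t})$, then $\varrho$ has an upper barrier $\til{\varrho}$ at $(x,t)$ with $\square \til{\varrho} \geq - C/\sqrt{t}$ there.
\item If $\brs{\Rm} \leq s^{-2}$ on $B_t(x_0,s) \cup B_t(x,s)$, then the lower left Dini derivative of $d(x,\cdot)$ at $t$ is at least $- C/s$.
\end{enumerate}
\begin{proof} Fix $t$. By local compactness $B_t(x_0,r')$ is relatively compact for some $r' > r$. On this ball $g_{t'} \to g_t$ uniformly as $t' \to t$. Hence $B_{t'}(x_0,r) \subset B_t(x_0,r')$ for $t'$ near $t$, and $d(\cdot,t') \to d(\cdot,t)$ uniformly. This proves the first assertions.

If $d(x,t) < r$ there is a unit speed minimizing $g_t$-geodesic $c$ from $x_0$ to $x$. In (1), if $d(x,t) < \sqrt{t}$ then $\varrho = 2 \sqrt{t}$ nearby and there is nothing to prove. Otherwise let $\zeta(s) = \min \{ s/\sqrt{t}, 1 \}$. For small $Y \in T_x M$, extended to be parallel along $c$, let $\til{d}(\exp_x Y, t')$ be the $g_{t'}$-length of the curve $s \mapsto \exp_{c(s)} (\zeta(s) Y)$, where $\exp$ refers to $g_t$. This is an upper barrier for $d$. The second variation formula and the inequality $\del_t g \geq - 2 \Rc$ give, at $(x,t)$,
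\begin{align*}
\square \til{d} \geq - \int_0^{\sqrt{t}} \left( \frac{n-1}{t} + (1 - \zeta^2) \Rc(\dot c, \dot c) \right) ds \geq - \frac{C}{\sqrt{t}}.
\end{align*}
Then $\til{\varrho} = \sqrt{t}\, \xi(\til{d}/\sqrt{t})$ satisfies $\square \til{\varrho} \geq \xi' \square \til{d} - \xi''/\sqrt{t} \geq - C/\sqrt{t}$.

In (2), the second variation formula with a cutoff of width $s$ at each end gives $\int_c \Rc(\dot c, \dot c) \leq C/s$; if $c$ is shorter than $2s$ this follows directly from the curvature bound. So the time derivative of the length of $c$ is at least $-C/s$, which implies the claim.
\end{proof}
\end{lemma}

\subsection{Local entropy monotonicity}

\begin{prop} \label{p:local} Let $(M,g_t,H_t)$ be a generalized Ricci flow on $[t_0,t_1]$, and $\ell$ a depth function of speed $v$. Let $D \geq 120/v$ and $0 < \tau_1 \leq D^2$, and put
\begin{align*}
\Omega_0 = \{ \ell(\cdot,t_0) > 0 \}, \qquad \Omega_1 = \{ \ell(\cdot,t_1) > D \}.
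\end{align*}
\begin{enumerate}
\item If $\brs{H} \leq k$ on $\{\ell > 0\}$ for a constant $k$, then
\begin{align*}
\mu_{t_1}(\Omega_1, \tau_1) \geq \mu_{t_0}(\Omega_0, \tau_1 + t_1 - t_0) - \frac{C}{vD} - \frac16 k^2 (t_1 - t_0).
\end{align*}
\item If $t_0 = 0$, $\tau_1 \leq t_1$, and $Z \leq a/t + \ell^{-2}$ on $\{\ell > 0,\ t > 0\}$, then
\begin{align*}
\mu_{t_1}(\Omega_1, \tau_1) \geq \mu_0(\Omega_0, \tau_1 + t_1) - \frac{C}{vD}.
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof} Fix $w \in C^{\infty}_c(\Omega_1)$ with $\int w^2 dV_{g_{t_1}} = 1$.

\smallskip
\noindent \emph{Step 1: Passage to a closed manifold.} Choose a compact set $K \subset M$ with $\{\ell > 0\} \subset K \times [t_0,t_1]$. If $M$ is closed let $N = M$. Otherwise let $N$ be the double of a smooth compact domain containing $K$ in its interior. Smoothing the folding map in a collar gives a smooth map $\pi : N \to M$ which is the identity on a neighborhood $\mathcal U$ of the first copy of $K$. Replace $H_t$ by $\pi^* H_t$ and $g_t$ by $\pi^* g_t + \zeta g'$, where $g'$ is any metric on $N$, and $\zeta \geq 0$ is smooth, zero near $K$ and positive outside $\mathcal U$. We obtain a solution of (\ref{f:approx}) on $N$ which agrees with the given flow near $K$, and has $E = F = 0$ there. Replace $\ell$ by its positive part, extended by zero to $N$.

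Choose $0 < \kappa \leq 1/v$ so small that $Z$, $4 \brs{E}$, $\brs{F}$ and $(\brs{H} \brs{dF})^{1/2}$ are all at most $\kappa^{-2}$ on $N \times [t_0,t_1]$. Put $\sigma = \ell + \kappa$. Mollifying $45 \sigma^{-2}$ gives a smooth function $U$ with
\begin{align*}
30 \sigma^{-2} \leq U \leq 60 \sigma^{-2}, \qquad \brs{\N U} \leq 100 \sigma^{-3}.
\end{align*}
Where $\ell \leq \kappa$ we have $U \geq \kappa^{-2}$. Where $\ell > \kappa$ we have $U \geq \ell^{-2}$, and the flow is the original one. Thus $4 \brs{E} \leq U$ everywhere, and the hypotheses on $U$ in the corresponding case of Proposition \ref{p:mono} hold on all of $N$. The constants $C$ below do not depend on $N$ or $\kappa$.

\smallskip
\noindent \emph{Step 2: A comparison principle.} Let $j \in \{1,2,3\}$ and $c > 0$. We claim that for smooth $V$,
\begin{align} \label{f:comparison}
\left( \square + \tfrac12 U \right) V \leq c \left( \sigma^{-j-2} + v \sigma^{-j-1} \right), \quad V|_{t_0} \leq c \sigma^{-j} \qquad \Longrightarrow \qquad V \leq c \sigma^{-j}.
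\end{align}
At a point with $t > t_0$, take the lower barrier $\til{\sigma} = \til{\ell} + \kappa$ for $\sigma$ if $\ell > 0$, and $\til{\sigma} = \kappa$ if $\ell = 0$. In the first case $\square \til{\sigma}^{-j} \geq v \sigma^{-j-1} - 12 \sigma^{-j-2}$ at that point. In the second case $\square \til{\sigma}^{-j} = 0$ and $v \sigma \leq 1$. In both cases
\begin{align*}
\left( \square + \tfrac12 U \right) \til{\sigma}^{-j} \geq \sigma^{-j-2} + v \sigma^{-j-1}.
\end{align*}
If $V - c \sigma^{-j}$ had a positive maximum, then $V - c \til{\sigma}^{-j}$ would have a positive backward local maximum at the same point. This contradicts the differential inequalities, and proves (\ref{f:comparison}).

\smallskip
\noindent \emph{Step 3: The drift.} Choose $\chi \in C^{\infty}_c(\Omega_0)$ with $0 \leq \chi \leq 1$, $\brs{\N \chi} \leq v$, and $\chi = 1$ where $\ell(\cdot,t_0) \geq 3/v$. For $\varepsilon > 0$ solve
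\begin{align*}
(\square + U) \eta = 0, \qquad \eta|_{t_0} = \frac{\chi^2 + \varepsilon}{1 + \varepsilon}.
\end{align*}
Then $0 < \eta \leq 1$. Put $\varphi = \log \eta$ and $p = \brs{\N \eta}^2/\eta = \eta \brs{\N \varphi}^2$. At time $t_0$ we have $p \leq 4 v^2$, and both $p$ and $1 - \eta$ vanish unless $\sigma \leq 4/v$.

Since $(\square + U)(1 - \eta) = U$, (\ref{f:comparison}) with $j = 1$ gives
\begin{align} \label{f:eta}
1 - \eta \leq \frac{60}{v \sigma}.
\end{align}
In particular $\eta(\cdot,t_1) \geq \tfrac12$ on $\Omega_1$. Next, $\square \varphi = \brs{\N \varphi}^2 - U$. As in Hamilton's gradient estimate \cite{HamiltonHeat}, the Bochner formula and (\ref{f:approx}) yield
\begin{align*}
(\square + U) p = - \eta G - \eta E(\N \varphi, \N \varphi) - 2 \IP{\N \eta, \N U}.
\end{align*}
The second term is at most $\tfrac14 U p$, and the third is at most $\tfrac14 U p + 4 \brs{\N U}^2/U$. Hence $(\square + \tfrac12 U) p \leq C U^2 - \eta G$. By (\ref{f:comparison}) with $j = 2$, we conclude that
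\begin{align} \label{f:p}
p \leq C U, \qquad (\square + U) p \leq C U^2 - \eta G.
\end{align}
Finally let $V \geq 0$ solve $(\square + U) V = U^2$ with $V = p$ at time $t_0$. Then (\ref{f:comparison}) with $j = 2$ and $j = 3$ gives
\begin{align} \label{f:V}
V \leq C U, \qquad V \leq \frac{C}{v \sigma^3}.
\end{align}

\smallskip
\noindent \emph{Step 4: The measure.} Let $u > 0$ solve the backward problem
\begin{align*}
\del_t (u\, dV_g) = (- \Delta u + U u)\, dV_g, \qquad u|_{t_1} = c_{\varepsilon} \left( \frac{w^2}{\eta} + \varepsilon \right),
\end{align*}
where $c_{\varepsilon} \leq 1$ is chosen so that $\int \eta u\, dV_g = 1$ at time $t_1$. Write $[\psi]_t = \int_N \psi u\, dV_{g_t}$. For every smooth $\psi$,
\begin{align} \label{f:dual}
\frac{d}{dt} [\psi]_t = [(\square + U) \psi]_t.
\end{align}
So $dm = \eta u\, dV_g$ is a probability measure at all times. It satisfies
\begin{align*}
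\del_t\, dm = \divg (u \N \eta - \eta \N u)\, dV_g = \divg \left( \eta u \N ( 2 \varphi - \log (\eta u) ) \right) dV_g,
\end{align*}
which is (\ref{f:drift}).

We now estimate $\EE$. Below, $o(1)$ refers to $\varepsilon \to 0$ with $\kappa$ fixed. Take $\psi = 1$ in (\ref{f:dual}). Since $[1]_{t_0} \geq [\eta]_{t_0} = [\eta]_{t_1}$, and $\sigma \geq D$ on the support of $w$, (\ref{f:eta}) gives
\begin{align*}
\int_{t_0}^{t_1} [U]_t\, dt = [1]_{t_1} - [1]_{t_0} \leq [1 - \eta]_{t_1} \leq \frac{C}{vD} + o(1).
\end{align*}
Taking $\psi = \tau V$, and using (\ref{f:V}) and $\tau_1 \leq D^2$, we get
\begin{align*}
[\tau p]_{t_0} + \int_{t_0}^{t_1} [\tau U^2]_t\, dt = \tau_1 [V]_{t_1} + \int_{t_0}^{t_1} [V]_t\, dt \leq \frac{C}{vD} + o(1).
\end{align*}
Taking $\psi = \tau p$ and using (\ref{f:p}), we get
\begin{align*}
\int_{t_0}^{t_1} [\tau \eta G]_t\, dt \leq [\tau p]_{t_0} + C \int_{t_0}^{t_1} [\tau U^2]_t\, dt \leq \frac{C}{vD} + o(1).
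\end{align*}
Since $\eta (U + \brs{\N \varphi}^2) \leq U + p \leq C U$, these three estimates show that $\EE \leq C/(vD) + o(1)$.

\smallskip
\noindent \emph{Step 5: The endpoints.} Apply Proposition \ref{p:mono} and let $\varepsilon \to 0$. At time $t_1$ the density $\eta u = c_{\varepsilon} (w^2 + \varepsilon \eta)$ converges uniformly to $w^2$, and $\brs{\N \sqrt{\eta u}}^2 \leq \brs{\N w}^2 + \varepsilon p/4$. Hence
\begin{align*}
\limsup_{\varepsilon \to 0} \WW(t_1) \leq \WW(g_{t_1}, H_{t_1}, w, \tau_1).
\end{align*}
The functions $\eta$ converge smoothly, and are at least $\tfrac12$ on the support of $w$ at time $t_1$. So $u$ converges smoothly to some $u^0 \geq 0$. At time $t_0$ it follows that $\sqrt{\eta u}$ converges uniformly to $\chi \sqrt{u^0}$, which has unit $L^2$ norm and compact support in $\Omega_0$. By lower semicontinuity of the Dirichlet energy,
\begin{align*}
\liminf_{\varepsilon \to 0} \WW(t_0) \geq \mu_{t_0}(\Omega_0, \tau_1 + t_1 - t_0).
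\end{align*}
Taking the infimum over $w$ proves both statements.
\end{proof}

\section{Pseudolocality estimates} \label{s:pseudo}

In this section we first show that an almost nonnegative entropy improves a curvature bound. We then prove the main theorem by a continuity argument, and deduce the corollaries.

\subsection{An entropy gap}

The following lemma adapts a compactness argument of Wang \cite{WangB}. We use a known rigidity statement: a complete manifold $(M,g)$ of bounded curvature with $\mu(M,g,0,\tau) \geq 0$ for all small $\tau$ is isometric to $\mathbb R^n$. This is \cite[Lemma 3.1]{LNN}, applied to Shi's Ricci flow \cite{Shi} starting from $g$.

\begin{lemma} \label{l:gap} Given $n$ and $\alpha > 0$ there is $\delta_1 \in (0,1)$ with the following property. Let $(M,g_t,H_t)$ be a generalized Ricci flow on $[-\tfrac14, 0]$, and let $B = B_0(x, \delta_1^{-1})$ be relatively compact. If $\KK \leq 16$ on $B \times [-\tfrac14, 0]$ and $\nu_0(B, \tfrac{1}{16}) \geq - \delta_1$, then $\KK(x,0) < \alpha$ and $\inj_{g_0}(x) \geq 1/\alpha$.
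\begin{proof} We first recall the local derivative estimates (cf. \cite{Shi} and \cite[Chapter 5]{GRFbook}). The pair $\RR = (\Rm, \N H)$ satisfies
\begin{align*}
\square \RR = \RR * \RR + H * \N \RR + H * H * \RR.
\end{align*}
Suppose $H, \RR, \dots, \N^{j-1} \RR$ are bounded on a parabolic neighborhood. With constants depending on $j$ and these bounds, we then have
\begin{align*}
\square \brs{\N^{j-1} \RR}^2 \leq - \brs{\N^j \RR}^2 + C, \qquad \square \brs{\N^j \RR}^2 \leq - \brs{\N^{j+1} \RR}^2 + C \left( 1 + \brs{\N^j \RR}^2 \right).
\end{align*}
For large $C'$, Shi's quantity $\Phi = (C' + \brs{\N^{j-1} \RR}^2) \brs{\N^j \RR}^2$ therefore satisfies $\square \Phi \leq - C^{-1} \Phi^2 + C$. The maximum principle with a cutoff bounds $\Phi$ on a smaller neighborhood. By induction, all derivatives of $\Rm$ and $H$ are uniformly bounded at time $0$ on $B_0(x, \delta_1^{-1} - 1)$.

Now suppose there are counterexamples with $\delta_1 \to 0$. Test the entropy with a normalized cutoff function supported in $B_0(x,1)$. By volume comparison this gives $-1 \leq C + \log \Vol B_0(x,1)$, and so the injectivity radius at $x$ is bounded below by \cite{CGT}. A subsequence of the time $0$ slices then converges smoothly to a complete pointed limit $(M_{\infty}, g, H)$ with $\KK \leq 16$ (cf. \cite{HamiltonCpt}). Transplanting test functions gives
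\begin{align*}
\mu(M_{\infty}, g, 0, \tau) \geq \mu(M_{\infty}, g, H, \tau) \geq 0, \qquad 0 < \tau \leq \tfrac{1}{16}.
\end{align*}
Thus the limit is Euclidean space. Testing with cutoffs of the Gaussian $w^2 = (4 \pi \tau)^{-n/2} e^{-\brs{y}^2/4\tau}$ gives $- \tfrac{\tau}{12} \int \brs{H}^2 w^2 \geq 0$, so $H = 0$. Hence $\KK(x,0) \to 0$ and $\inj_{g_0}(x) \to \infty$ along the subsequence, a contradiction.
\end{proof}
\end{lemma}

\subsection{The pseudolocality estimate}

\begin{thm} \label{t:main2} (cf. Theorem \ref{t:main}) Given $n$ and $\alpha > 0$ there are $\delta, \Lambda > 0$ such that the following holds. Let $(M,g_t,H_t)$ be a generalized Ricci flow on $[0,T]$, let $k \geq 0$ be nonincreasing and integrable on $(0,T]$, and let $\omega(t) = \Lambda(\sqrt{t} + \int_0^t k)$. Suppose each $B_t(x_0,r)$ is relatively compact, $\nu_0(B_0(x_0,r), 2T) \geq - \delta$, and $\brs{H} \leq k(t)$ on $B_t(x_0,r) \setminus B_t(x_0, r - \omega(t))$. Then $\KK \leq \alpha/t$ and $\inj_{g_t} \geq \sqrt{t}/\alpha$ on $B_t(x_0, r - \omega(t))$ for $t \in (0,T]$.
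\end{thm}

\begin{proof} We may assume $\alpha \leq a$. Take $\delta_1$ from Lemma \ref{l:gap}. Let $A \geq 2/\delta_1$ and $L \geq 240$ be large constants, to be fixed below in terms of $n$ and $\alpha$, and set
\begin{align*}
\delta = \delta_1/2, \qquad \Lambda = A + 2 + 4AL.
\end{align*}
The conclusion is empty when $\omega(t) \geq r$, so after decreasing $T$ we may assume $\omega(T) \leq r$. With $d$ and $\varrho$ as in (\ref{f:varrho}), define
\begin{align*}
\bar{k}(t) = k(t/2) + t^{-1/2}, \qquad I(t) = \int_0^t \bar{k}, \qquad \ell = \frac{r - \varrho}{A} - 2 L I(t), \qquad \rho = \min \{ \sqrt{t}, \ell_+ \}.
\end{align*}
We have $I \geq 2 \sqrt{t}$ and $(A + 2) \sqrt{t} + 2 A L I \leq \omega \leq r$. Since $\varrho \leq d + 2 \sqrt{t}$, with $\varrho = 2 \sqrt{t}$ where $d \leq \sqrt{t}$, it follows that
\begin{align} \label{f:core}
\rho = \sqrt{t} \qquad \text{on } B_t(x_0, r - \omega(t)) \cup B_t(x_0, \sqrt{t}).
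\end{align}

By Lemma \ref{l:distance}, the function $\rho^2 \KK$ is continuous with compact support in $M \times [0,T]$, and it vanishes at $t = 0$. It therefore suffices to prove the following claim. Indeed, the claim excludes a first time at which $\rho^2 \KK$ reaches $\alpha$, and the theorem then follows from the claim and (\ref{f:core}).

\smallskip
\noindent \emph{Claim. Suppose $\bar{t} \in (0,T]$ and $\rho^2 \KK \leq \alpha$ on $M \times [0,\bar{t}]$. Then at every point $(\bar{x},\bar{t})$ with $\ell > 0$ we have $\rho^2 \KK < \alpha$ and $\inj \geq \rho/\alpha$.}

\smallskip
Write $\bar{\ell}$ and $\bar{\rho}$ for the values of $\ell$ and $\rho$ at $(\bar{x},\bar{t})$, and put
\begin{align*}
v = L \bar{k}(\bar{t}) \geq L/\sqrt{\bar{t}}, \qquad B = B_{\bar{t}}(\bar{x}, A \bar{\rho}/2).
\end{align*}
Since $\ell(\cdot,\bar{t})$ is $A^{-1}$-Lipschitz, it exceeds $\bar{\ell}/2$ on $B$. In particular $B$ is relatively compact. We verify the hypotheses of Lemma \ref{l:gap} on $B$ at scale $\bar{\rho}$.

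\smallskip
\noindent \emph{Step 1: Speed and torsion.} By (\ref{f:core}), Lemma \ref{l:distance} (1) applies for $0 < t \leq \bar{t}$. The function $I$ is concave, so it lies below the line through $(t,I(t))$ of slope $\bar{k}(t)$. Hence at each point of $\{d < r\}$ with $0 < t \leq \bar{t}$, the function $\ell$ has a lower barrier with
\begin{align} \label{f:speed}
\square \til{\ell} \leq \frac{C}{\sqrt{t}} - 2 L \bar{k}(t) \leq - L \bar{k}(t) \leq - v,
\end{align}
provided $L$ is large. Thus $\ell$ is a depth function of speed $v$ on $[0,\bar{t}]$. Next, (\ref{f:core}) gives $\brs{H} \leq t^{-1/2}$ on $B_t(x_0, r - \omega(t))$, while $\brs{H} \leq k(t)$ on the shell. Therefore
\begin{align} \label{f:Hbound}
\brs{H} \leq 2 \bar{k}(\bar{t}) = 2v/L \qquad \text{on } B_t(x_0,r), \quad t \in [\bar{t}/2, \bar{t}].
\end{align}

\smallskip
\noindent \emph{Step 2: Entropy.} We use both parts of Proposition \ref{p:local}. Part (1), on a short final time interval, carries us to a depth at which part (2) is effective. Set
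\begin{align*}
D = \frac{\bar{\ell}}{4} + \frac{L}{v}, \qquad s = \frac{4L}{v^2} \leq \frac{\bar{t}}{4}, \qquad t' = \bar{t} - s, \qquad \ell' = \ell + \frac{v}{2} (t - t') - D.
\end{align*}
For $t \in [t',\bar{t}]$ we have $\ell' \leq \ell + L/v \leq \ell + \sqrt{\bar{t}}$, and $\ell \leq - 4 L \sqrt{t}$ where $d = r$. So $\{\ell' > 0\} \subset \{d < r\}$. By (\ref{f:speed}), $\ell'$ is a depth function of speed $v/2$ on $[t',\bar{t}]$. Furthermore
\begin{align*}
\{ \ell'(\cdot,\bar{t}) > D \} = \{ \ell(\cdot,\bar{t}) > \bar{\ell}/2 \} \supset B, \qquad \{ \ell'(\cdot,t') > 0 \} = \{ \ell(\cdot,t') > D \} =: \Omega'.
\end{align*}
Let $0 < \tau \leq \bar{\rho}^2/16$. Then $\tau + s \leq \min \{ D^2, t' \}$, and $vD \geq L \geq 240$. Proposition \ref{p:local} (1) for $\ell'$, together with (\ref{f:Hbound}), gives
\begin{align*}
\mu_{\bar{t}}(B, \tau) \geq \mu_{t'}(\Omega', \tau + s) - \frac{C}{L} - \frac16 \cdot \frac{4v^2}{L^2} \cdot \frac{4L}{v^2}.
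\end{align*}
On $\{\ell > 0\}$, for $0 < t \leq t'$, we have $Z \leq \alpha \rho^{-2} \leq a/t + \ell^{-2}$. So Proposition \ref{p:local} (2) for $\ell$ gives
\begin{align*}
\mu_{t'}(\Omega', \tau + s) \geq \mu_0(B_0(x_0,r), \tau + \bar{t}) - \frac{C}{L} \geq - \delta - \frac{C}{L}.
\end{align*}
Fixing $L$ large, we conclude that $\nu_{\bar{t}}(B, \bar{\rho}^2/16) \geq - \delta_1$.

\smallskip
\noindent \emph{Step 3: Curvature.} Let $y \in B$. We show that $\ell(y,t) \geq \bar{\ell}/4$ for $t \in [\bar{t} - \bar{\rho}^2/4, \bar{t}]$. Suppose this holds on a subinterval $[t_*, \bar{t}]$. For $t$ in this subinterval, the Lipschitz bound for $\ell$ and (\ref{f:core}) give $\rho \geq \bar{\rho}/8$ on $B_t(y, \bar{\rho}/8) \cup B_t(x_0, \bar{\rho}/8)$. Thus $\brs{\Rm} \leq 64 \bar{\rho}^{-2}$ there, and Lemma \ref{l:distance} (2) yields $d(y,t_*) \leq d(y,\bar{t}) + C \bar{\rho}$. By the monotonicity properties of $\varrho$ and $I$,
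\begin{align*}
\ell(y,t_*) \geq \ell(y,\bar{t}) - C \bar{\rho}/A > \bar{\ell}/4,
\end{align*}
once $A$ is fixed large. By continuity the bound holds on the whole interval. Hence $\rho \geq \bar{\rho}/4$ and $\KK \leq 16 \bar{\rho}^{-2}$ on $B \times [\bar{t} - \bar{\rho}^2/4, \bar{t}]$.

After parabolic rescaling by $\bar{\rho}^{-2}$, the ball $B$ has radius $A/2 \geq \delta_1^{-1}$. Lemma \ref{l:gap} now proves the claim.
\end{proof}

\subsection{Applications} \label{ss:applications}

\begin{proof}[Proof of Corollary \ref{c:weighted}] Let $w \in C^{\infty}_c(B_0(x_0,r))$ be normalized, and put $\psi = w e^{\phi/2}$. Integration by parts at time $0$ gives
\begin{align*}
\WW(g,H,w,\tau) =&\ \int_M \left( 4 \tau \brs{\N \psi}^2 - \psi^2 \log \psi^2 \right) e^{-\phi} dV_g - \tfrac{n}{2} \log (4 \pi \tau) - n\\
&\ + \int_M \left( \tau R^{H,\phi} + \phi \right) w^2 dV_g.
\end{align*}
The first line is at least $\log (I_n^{\phi}/c_n)$. This is the weighted logarithmic Sobolev inequality \cite[Theorem 4.7]{Streets}, applied to the metric $g/2\tau$. Hence
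\begin{align*}
\nu_0(B_0(x_0,r), 2T) \geq \log (1 - \delta) - \delta - 2 \epsilon^2.
\end{align*}
Also $\omega(T) \leq 2 \Lambda \epsilon r \leq r/2$ for small $\epsilon$. So Theorem \ref{t:main2} applies when $\delta$ and $\epsilon$ are small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lifespan}] Assume $\alpha \leq \tfrac12$, and choose $\epsilon \leq \tfrac12$ with $3 \Lambda \epsilon < 1$. The flow exists for a short time \cite[Chapter 5]{GRFbook}. Let $t_* > 0$ be the supremum of the times $T \leq (\epsilon r)^2$ such that it exists and satisfies $t \brs{H}^2 \leq 1$ on $[0,T]$. Apply Theorem \ref{t:main2} at each center with $k = t^{-1/2}$, so that $\omega = 3 \Lambda \sqrt{t} < r$. This gives the stated estimates on $(0,t_*)$. By the derivative estimates in the proof of Lemma \ref{l:gap}, the flow extends smoothly to $t_*$, and hence beyond it. As $t_* \brs{H}^2 \leq \tfrac12$ at time $t_*$, we must have $t_* = (\epsilon r)^2$.
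\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ricci}] Assume $\alpha \leq \tfrac12$. By continuity it suffices to prove the conclusion at a time $\bar{t}$ under the assumption that $\brs{\Rm} \leq 1/t$ on $B_t(x_0,\sqrt{t})$ for $0 < t \leq \bar{t}$. Let $r = \delta^{-1} \sqrt{\bar{t}/2}$ and $v = \bar{t}^{-1/2}$. By Lemma \ref{l:distance}, $\ell = r - \varrho - C \sqrt{t} - vt$ is a depth function of speed $v$ for a suitable $C$. Apply Proposition \ref{p:local} (1) on $[0,\bar{t}/2]$ with $k = 0$ and $D = r/2$. For small $\delta$ and $0 < \tau \leq \bar{t}$ we obtain
\begin{align*}
\mu_{\bar{t}/2}(B_{\bar{t}/2}(x_0,r/4), \tau) \geq \mu_0(B_0(x_0,r), \tau + \bar{t}/2) - C \delta \geq - (C + 1) \delta,
\end{align*}
where we used $r \leq \delta^{-1} \sqrt{\tau + \bar{t}/2}$. Now apply Theorem \ref{t:main2} on $[\bar{t}/2, \bar{t}]$, with radius $r/4$, with $k = 0$, and with $\alpha/2$ in place of $\alpha$. It gives the required estimates on $B_{\bar{t}}(x_0, r/4 - \Lambda \sqrt{\bar{t}})$, which contains $B_{\bar{t}}(x_0, \sqrt{\bar{t}}/\alpha)$ for small $\delta$.
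\end{proof}

\begin{proof}[Proof of Corollary \ref{c:unique}] The initial entropy of every ball is nonnegative, by the Euclidean logarithmic Sobolev inequality. Apply Theorem \ref{t:main2} with $\alpha = 1$ and $k = K(1 + r)$. For $t \leq t_1 := (2 \Lambda K)^{-1}$ we have $r - \omega(t) \to \infty$ as $r \to \infty$, so $\KK \leq 1/t$ everywhere for these times. Now apply the theorem again with $k = t^{-1/2}$ and arbitrary $\alpha$, and let $r \to \infty$. We find $\KK \equiv 0$, so the flow is static up to time $t_1$. Repeating the argument covers the whole interval of existence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CHS} C. G. Callan, J. A. Harvey, A. Strominger, \emph{World sheet approach to heterotic instantons and solitons}, Nuclear Phys. B 359 (1991), 611--634.

\bibitem{CTY} A. Chau, L.-F. Tam, C. Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. 63 (2011), 55--85.

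\bibitem{CGT} J. Cheeger, M. Gromov, M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.

\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009), 363--382.

\bibitem{Cheng} L. Cheng, \emph{Pseudolocality theorems of Ricci flows on incomplete manifolds}, arXiv:2210.15397.

\bibitem{GRFbook} M. Garcia-Fernandez, J. Streets, \emph{Generalized Ricci Flow}, University Lecture Series 76, Amer. Math. Soc., 2021.

\bibitem{HamiltonHeat} R. S. Hamilton, \emph{A matrix Harnack estimate for the heat equation}, Comm. Anal. Geom. 1 (1993), 113--126.

\bibitem{HamiltonCpt} R. S. Hamilton, \emph{A compactness property for solutions of the Ricci flow}, Amer. J. Math. 117 (1995), 545--572.

\bibitem{HY} W. He, L. Yan, \emph{Pseudolocality of $G_2$-Laplacian flow}, arXiv:2610.38408.

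\bibitem{HP1} S. Huang, Z. Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

\bibitem{HP2} S. Huang, Z. Peng, \emph{Local entropy and pseudolocality for complete Ricci flows}, arXiv:2612.05623.

\bibitem{LNN} M.-C. Lee, A. Naber, R. Neumayer, \emph{$d_p$ convergence and $\epsilon$-regularity theorems for entropy and scalar curvature lower bounds}, Geom. Topol. 27 (2023), 227--350; arXiv:2010.15663.

\bibitem{Li} X. Li, \emph{Nash entropy and heat kernel on generalized Ricci flow}, arXiv:2212.05414.

\bibitem{Perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989), 223--301.

\bibitem{ST} M. Simon, P. M. Topping, \emph{Local control on the geometry in 3D Ricci flow}, J. Differential Geom. 122 (2022), 467--518.

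\bibitem{Streets} J. Streets, \emph{Scalar curvature, entropy, and generalized Ricci flow}, Int. Math. Res. Not. IMRN (2023), no. 11, 9481--9510; arXiv:2207.13197.

\bibitem{TW} G. Tian, B. Wang, \emph{On the structure of almost Einstein manifolds}, J. Amer. Math. Soc. 28 (2015), 1169--1209.

\bibitem{WangA} B. Wang, \emph{The local entropy along Ricci flow, Part A: the no-local-collapsing theorems}, Camb. J. Math. 6 (2018), 267--346.

\bibitem{WangB} B. Wang, \emph{The local entropy along Ricci flow, Part B: the pseudo-locality theorems}, arXiv:2010.09981.

\end{thebibliography}

\end{document}
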